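\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{MainThm}{Main Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\last}{last}
\newcommand{\rs}{{\restriction}}
\newcommand{\bd}{\mathbf d}
\newcommand{\cF}{\mathcal F}
\newcommand{\BB}{\mathbb B}

\begin{document}
\title{Creature forcing and large continuum: Neither P-points nor Q-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is consistent, relative to ZFC, that there are no P-points and no rapid
ultrafilters. In particular, ZFC does not prove that there is a P-point or a
Q-point. The model is obtained by a countable support creature forcing that
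adds a tower of length $\omega_2$, followed by a ccc algebra whose countably
generated parts are measure algebras.
\end{abstract}
\maketitle

\section*{Introduction}

Let $U$ be a nonprincipal ultrafilter on $\omega$. It is a \emph{P-point} if
every countable subset of $U$ has a pseudointersection in $U$. It is a
\emph{Q-point} if it contains a selector for every partition of $\omega$ into
finite sets. It is \emph{rapid} if for every $f\in\omega^\omega$ there is
$Y\in U$ with $|Y\cap f(n)|\le n$ for all $n$. Every Q-point is rapid.

Miller~\cite{Mi} proved that there are no rapid ultrafilters in Laver's model,
and Shelah (see~\cite{Wi}) constructed a model without P-points. It is an old
question whether P-points and Q-points can be absent from the same model; see
for example~\cite{HvM,Sh}. There is a P-point if
$\mathfrak d=2^{\aleph_0}$~\cite{Ke}, and there is a Q-point if
$\mathfrak d=\aleph_1$ (see~\cite{Mi}). So such a model has to satisfy
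$\aleph_1<\mathfrak d<2^{\aleph_0}$. This is out of reach for the usual
countable support iterations, and the question has become a standard test
problem for forcing with large continuum.

Each half is known to be consistent with large continuum. Judah and
Shelah~\cite{JS} showed this for rapid ultrafilters. Chodounsk\'y and
Guzm\'an~\cite{CG} showed it for P-points (see also~\cite{CGV}); their models
satisfy $\mathfrak d=\aleph_1$ and therefore contain Q-points. We answer the
question:

\begin{MainThm}
Assume $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$, and let
$\mu=2^{\aleph_2}$. Then some cardinal preserving forcing notion forces
$\mathfrak d=\aleph_2$, $2^{\aleph_0}=\mu$, and that there are no P-points and
no rapid ultrafilters. In particular there are no Q-points in the extension.
\end{MainThm}

We first add two $\subseteq^*$-decreasing towers $(a_\xi)_{\xi<\omega_1}$ and
$(b_\beta)_{\beta<\omega_2}$, such that every ultrafilter is far away from one
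of them. A rapid ultrafilter would have to stay close to the second tower,
and this will be impossible because that tower avoids all thin sets. Then we
add, for each of the towers, many random sequences such that any two of them
are equal outside some member of the tower and independent on that member.
Their partial sums cannot all converge along a P-point that is far away from
the tower.

The first forcing is modelled on the construction of Kellner and
Shelah~\cite{KS}. From there we take countable supports with finitely many
active indices at each level, creatures that have an answer to every
conceivable past, and rapid reading. Norms and halving are replaced by a finite
game, which anticipates all future amalgamations, and by a theorem on
idempotents. The latter uses the Galvin--Glazer method (see~\cite{HS}) and is
related to Gowers' theorem~\cite{Go} and to Matet forcing~\cite{Bl}. The
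compact ``promises'' go back to Laflamme's forcing with $F_\sigma$
filters~\cite{La}. The argument against rapid ultrafilters builds
on~\cite{Mi} and on its measure theoretic version in~\cite{JS}. The argument
against P-points combines the parity idea of~\cite{CG} with a Borel--Cantelli
argument like the one in Kunen's proof that the random model has no selective
ultrafilters.

Section~1 develops the creature forcing, and Section~2 contains the
application.

\section{The creature forcing construction}

\subsection{The basic definitions}

A \emph{submeasure} is a monotone subadditive function
$\varphi:[\omega]^{<\omega}\to[0,\infty)$ with $\varphi(\emptyset)=0$. A
\emph{promise} is a set of submeasures that contains $0$ and is compact in the
topology of pointwise convergence. We add promises elementwise, and $NK$ is the
sum of $N$ copies of $K$.

\begin{Def}
A \emph{parameter} $(L,e,s,\Pi)$ consists of the following.
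\begin{itemize}
\item A countable set $L$ of ordinals, called \emph{rows}, with $0\in L$.
\item A finite-to-one function $e:L\to\omega$ that takes its minimum at $0$.
Row $\beta$ is \emph{active} at time $t$, and $(\beta,t)$ is an \emph{active
pair}, if $t\ge e(\beta)$.
\item A set $s\subseteq L\times\omega$ of inactive pairs, the \emph{trunk}.
\item A countable set $\Pi$ of promises.
\end{itemize}
For $z\subseteq L\times\omega$ let $z[\beta]=\{t:(\beta,t)\in z\}$, the set of
times at which row $\beta$ \emph{fires}. For a set $M$ of ordinals let
$z\rs M=z\cap(M\times\omega)$. A \emph{cut} is an element of $L\cup\{\infty\}$,
and $z\rs\infty=z$. Intervals such as $[\gamma,\delta]$ are intervals of cuts.

A \emph{state} is a set $z\subseteq L\times\omega$ with $z\triangle s$ finite.
A \emph{word} is a finite set $w$ of active pairs such that whenever a row
fires, all smaller active rows fire at the same time. So $w[0]$ is the set of
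all times of $w$. The word is \emph{above} $n$ if $w[0]\cap n=\emptyset$, and
$\core(w)$ is the set of $t\in w[0]$ at which all active rows fire. We say that
$w$ \emph{follows} $z$ if its times are later than those of all active pairs in
$z$, and then we write $z+w$ for $z\cup w$.

A \emph{family} $A$ assigns to each state $z$ a set $A(z)$ of words following
$z$. A \emph{creature} is a family with only finitely many pairs $(z,w)$ such
that $w\in A(z)$.
\end{Def}

\begin{Def}
A \emph{test} $(S,\bd,K,n)$ consists of a finite set $S$ of states, a finite
$\bd\subseteq L$ containing $0$, a finite sum $K$ of elements of $\Pi$
(repetitions allowed), and $n\in\omega$. Together with a family $A$ it defines
a game with $n$ rounds. In round $i$ the opponent names $z_i\in S$,
$\delta_i\in\bd$ and $\varphi_i\in K$. If $\delta_i>0$, he also has to name a
\emph{parent} $\pi(i)<i$ with $z_{\pi(i)}\rs\delta_i=z_i\rs\delta_i$. We have to
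answer with a word $w_i\in A(z_i)$ such that
\begin{enumerate}
\item[(G1)] $w_i\rs\delta_i=w_{\pi(i)}\rs\delta_i$ if $\delta_i>0$,
\item[(G2)] $\core(w_i)\ne\emptyset$, and
$w_i[\delta_i]\subseteq\core(w_{i-1})$ if $i>0$,
\item[(G3)] $\varphi_i(w_i[\delta_i])<1$,
\item[(G4)] $w_i$ is above $n$ and above $e(\delta)$ for all $\delta\in\bd$.
\end{enumerate}
$A$ \emph{passes} the test if we have a strategy for answering in all rounds,
and $A$ is \emph{large} if it passes all tests.
\end{Def}

Note that $\core(w_i)\subseteq w_i[\delta_i]$, so the cores decrease. Enlarging
a component of a test makes it harder, and any two tests have a common
enlargement. One should think of a round as the request for a new copy of the
rows $\ge\delta_i$, to be placed above all rows produced so far.

\begin{Lem}\label{lem:big}
\begin{enumerate}
\item If $A$ passes a test, then so does some creature contained in $A$.
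\item If $A$ is large and $A(z^*)=B_0\cup B_1$, then $A$ remains large when
$A(z^*)$ is replaced by a suitable one of $B_0,B_1$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Use induction on the number of remaining rounds. A winning answer to
$\varphi_i$ is a winning answer to all submeasures near $\varphi_i$, and $K$ is
compact.

(2) Otherwise there is one test $(S,\bd,K,n)$ in which the opponent has winning
strategies $\Theta_0,\Theta_1$ against the two smaller families. List
$\bd\cup\{\infty\}$ as $0=d_0<\dots<d_r=\infty$, and choose
$N\to(rn)^r_2$.

Let the opponent play a longer game against $A$. It has one round for each
pair $(\sigma,z\rs d_{|\sigma|})$, where $z\in S$, $\sigma\subseteq N$ and
$1\le|\sigma|\le r$. The rounds are played in the order of $\max\sigma$. In
such a round he names a state in $S$ with the given restriction, the cut
$d_{|\sigma|-1}$, and (if $|\sigma|>1$) the parent
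$(\sigma\setminus\{\max\sigma\},z\rs d_{|\sigma|-1})$. His submeasure is the
sum of all submeasures that $\Theta_0$ or $\Theta_1$ proposes after some
sequence of fewer than $n$ of our earlier answers. All this is covered by a
single test, so we can answer. Call the answers $w(\sigma,z)$.

There are $Y\in[N]^{rn}$ and $\epsilon<2$ such that
$w(\sigma,z^*)\in B_\epsilon$ for all $\sigma\in[Y]^r$. We now defeat
$\Theta_\epsilon$. If it names $z_i$ and $\delta_i=d_l$, we answer
$w(\sigma_i,z_i)$, where $\sigma_i$ consists of the first $l$ elements of
$\sigma_{\pi(i)}$ and the next $r-l$ unused elements of $Y$. Then (G1) holds.
Row $d_l$ of this answer is row $d_l$ of $w(\sigma,z_i)$, where $\sigma$
consists of the first $l+1$ elements of $\sigma_i$. In the long game that word
was played, with cut $d_l$, after all our previous answers. This gives (G2) and
(G3).
\end{proof}

\begin{Def}
An \emph{$A$-step} from $z$ with cut $\delta$ is a word $w\rs\delta$ following
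$z$, where $w\in A(z')$ for some state $z'$ with $z'\rs\delta=z\rs\delta$. The
step is \emph{full} if $\delta=\infty$. The empty word always counts as a step
with cut $0$. A \emph{path} from $z$ is a finite sequence $w_0,w_1,\dots$ in
which $w_k$ is a step from $z+w_0+\dots+w_{k-1}$.

$A$ is \emph{closed} if there is $h:L\to\omega$ with the following property: If
a path from $z$ contains a full step, and each of its steps with a cut
$\delta\in L$ is above $h(\delta)$, then the sum of the path is in $A(z)$.
\end{Def}

Discarding all words that are not above a given number preserves both largeness
and closedness.

\begin{Def}
A \emph{window sequence} $\bar C$ consists of numbers $e(0)\le m_0<m_1<\cdots$,
increasing finite sets $\bd_k\ni0$ with union $L$, an increasing cofinal
sequence $(K_k)$ of finite sums from $\Pi$, and creatures $C_k$. Let $S_k$ be
the finite set of states that differ from $s$ only inside
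$\{\beta:e(\beta)<m_k\}\times m_k$. We require:
\begin{itemize}
\item $C_k$ passes $(S_k,\bd_k,2^{k+1}K_k,m_k)$, and $C_k(z)=\emptyset$ for
$z\notin S_k$;
\item the words of $C_k$ have their times in the \emph{window} $[m_k,m_{k+1})$,
and they are above $e(\delta)$ for all $\delta\in\bd_k$.
\end{itemize}
A \emph{step in window $k$} is a $C_k$-step with cut in $\bd_k\cup\{\infty\}$.
Let $\langle\bar C\rangle(z)$ be the set of sums of those paths from $z$ that
consist of such steps and contain a full step.
\end{Def}

A path has at most one nonempty step in each window, and a step in window $k$
leads from $S_k$ into $S_{k+1}$. The family $\langle\bar C\rangle$ is large. It
is also closed: If a path from $z'$ uses only windows with $\delta\in\bd_k$,
and we restrict each of its steps to $\delta$, then we get a path from any $z$
with $z\rs\delta=z'\rs\delta$ which it follows.

We always construct window sequences by recursion. We can start with an
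arbitrarily hard test. Given $m_k$, we can take $\bd_k$ as large as we like,
then choose $C_k$ inside any large family and above any given number (by
Lemma~\ref{lem:big}), and then take $m_{k+1}$ as large as we like. If all $C_k$
are chosen inside a closed family $A$, we choose them late enough to get
$\langle\bar C\rangle\subseteq A$.

\begin{Lem}\label{lem:combine}
Fix a window sequence, a test below $(S_{k_0},\bd_{k_0},K_{k_0},m_{k_0})$, and
finitely many windows $k\ge k_0$. In round $i$, call a window \emph{available}
if all our earlier answers made a full step in it. We can build the answer
$w_i$ as the sum of a path from $z_i$, choosing in each window one of the
following:
\begin{itemize}
\item \emph{Copy:} use the step of the parent, restricted to $\delta_i$ (the
empty step if $\delta_i=0$).
\item \emph{Play} (only in an available window): name a cut
$\gamma\ge\delta_i$ in $\bd_k\cup\{\infty\}$, and receive some step with cut
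$\gamma$.
\end{itemize}
The choices may depend on the path so far. Conditions {\rm(G1)--(G4)} hold as
long as each answer contains a full step. Moreover
$\varphi_i(w_i[\delta_i])<2^{-k_0}$.
\end{Lem}

\begin{proof}
Run a separate game for each $C_k$. To play in window $k$, submit the current
state, $\delta_i$, $\pi(i)$ and $2^{k+1}\varphi_i$ to the winning strategy for
$C_k$, and restrict its answer to $\gamma$. This is a legal request, since by
induction the current state agrees below $\delta_i$ with the state that the
parent had at this window. Row $\delta_i$ fires only in windows where we play.
So (G2) holds window by window, and (G3) follows from subadditivity.
\end{proof}

\subsection{Enlarging the parameter}

Assume that $(L',e',s',\Pi)$ is a parameter with $L'\supseteq L$,
$e'\supseteq e$ and $s'\rs L=s$. For $\gamma\in L'$ let
$\gamma^L=\min(L\setminus\gamma)$, where $\min\emptyset=\infty$. The
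\emph{pullback} of a family $A$ on $L$ assigns to $z$ the words $w$ following
$z$ with $w\rs L\in A(z\rs L)$. A step with cut $\gamma$ restricts to an
$A$-step with cut $\gamma^L$, so the pullback of a closed family is closed.

\begin{Lem}\label{lem:rows}
The pullback of a large family is large.

Assume in addition that $L'=L\cup\{\gamma^*\}$ with $\gamma^*$ above $L$, and
that $\psi$ maps the states on $L$ into a fixed finite sum from $\Pi$. Then the
pullback remains large if we keep at $z$ only the words $w$ with
$\psi((z+w)\rs L)(w[\gamma^*])<1$.
\end{Lem}

\begin{proof}
We simulate a round $(z,\gamma,\varphi)$ by at most two rounds of a
sufficiently hard game for $A$. The rows below $\gamma$ are taken from the
parent.

If $\delta=\gamma^L$ is not $\infty$, we first request a word $w$ for
$z\rs L$, $\delta$ and $\varphi$. As parent we name the round that produced the
$L$-part of the given parent. A row $\beta\ge\gamma$ with $\beta^L\ne\infty$
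fires at those $t\in w[\delta]$ at which it is active and all active rows
$\le\beta$ of $w$ fire.

In either case we then request an auxiliary word $w'$ with cut $0$ and
submeasure $\varphi$. The rows $\ge\gamma$ that lie above $L$ fire, when active,
exactly on $w'[0]$. For the second statement, add the relevant value of $\psi$
to $\varphi$; it is known at this point.

The core of our answer contains $w'[0]$, and the cores in the game for $A$
decrease. It follows that all answers are words and satisfy (G1)--(G4).
\end{proof}

\begin{Lem}\label{lem:double}
Let $L=R\cup M$ and $L'=R\cup M'$, where $0\in R<M<M'$. Assume that the order
isomorphism $L\to L'$ carries a parameter and a large family $A$ to a parameter
and a family $A'$. Then the intersection of the two pullbacks to $L\cup L'$ is
large.
\end{Lem}

\begin{proof}
Let $\delta=\min M$. We identify $A'$ with $A$, and answer with pairs $(w,w')$
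taken from one game for $A$, such that $w'\rs\delta=w\rs\delta$ and
$w'[\delta]\subseteq\core(w)$. Such a pair forms a word on $L\cup L'$ with core
$\core(w')$.

If the opponent's cut is in $L$, request $w$ with this cut and submeasure, with
the first word of the parent pair as parent. Then request $w'$ with cut
$\delta$ and parent $w$. If his cut is in $M'$, keep the first word of the
parent pair, and request $w'$ with his cut and submeasure and with the second
word of the parent pair as parent. In each request the state is the appropriate
restriction of the opponent's state.
\end{proof}

Given an interval partition $(I_i)_{i\in\omega}$ of $\omega$ and
$p:\omega\to[0,\infty)$, we set
$\varphi_p(Y)=\sum\{p(i):I_i\cap Y\neq\emptyset\}$.

\begin{Lem}\label{lem:promise}
Let $A$ be large and closed, and let $(I_i)$ be an interval partition. There is
an increasing sequence $(n_l)$ such that $A$ remains large when we add to $\Pi$
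the promise
\[
K^*=\Bigl\{\varphi_p:\ \sum\nolimits_{i<n_l}p(i)\le l+2\text{ for all }l\Bigr\}.
\]
\end{Lem}

\begin{proof}
Choose $\langle\bar C\rangle\subseteq A$ such that each window is a union of
intervals $I_i$. Choose $n_l$ such that the windows $k$ with
$2^l\le k<2^{l+1}$ are covered by the $I_i$ with $i<n_l$.

Consider a test with $n$ rounds and submeasures from $K+NK^*$, where $K$ is a
sum from $\Pi$. Take $l\geq1$ so large that Lemma~\ref{lem:combine} applies to
these $2^l$ windows and to the test with $K$ alone, and that $2^l\ge M^n$ for
$M=2N(l+2)+1$. Before round $i$ we will have at least $M^{n-i}$ available
windows. If the opponent names $\varphi+\psi$ with $\varphi\in K$ and
$\psi\in NK^*$, then $M^{n-i-1}$ of them have total $\psi$-mass less than
$1/2$. Play full steps in these, using $\varphi$, and copy in the others.
\end{proof}

\subsection{Bigness: absorbing systems}

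Lemma~\ref{lem:big} handles one colouring of the words. For rapid reading we
need much more: the colour must not change when arbitrary steps are inserted in
front of a word.

\begin{Def}
A \emph{system} $u$ assigns to each state $z$ an ultrafilter $u(z)$ on the
words which, for each $n$, contains the set of words above $n$. For a function
$F$ from the states to a compact Hausdorff space, let
\[
uF(z)=\lim_{w\to u(z)}F(z+w).
\]
The product $ux$ of two systems is defined by $(ux)F=u(xF)$. We write
$u\rs\delta$ for the image of $u$ under $w\mapsto w\rs\delta$. A
\emph{$\delta$-system} is a system $x=x\rs\delta$ such that $x(z)$ depends only
on $z\rs\delta$. A system $u$ is \emph{on} $A$ if $A(z)\in u(z)$ for all $z$,
and it is \emph{good} if every family it is on is large.
\end{Def}

The systems form a compact Hausdorff semigroup in which the maps $u\mapsto ux$
are continuous. Its identity is concentrated on the empty word. We will use
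that in such a semigroup every nonempty right ideal contains an
idempotent~\cite[Theorem~2.7]{HS}. If $x\rs\delta$ is a $\delta$-system, then
$(ux)\rs\delta=(u\rs\delta)(x\rs\delta)$.

\begin{Lem}\label{lem:good}
\begin{enumerate}
\item If $u$ is good, then $u\rs\delta$ is a $\delta$-system.
\item The good systems form a closed subsemigroup.
\item Let $Z_z$ be closed sets of ultrafilters such that every family with
$A(z)\in\bigcap Z_z$ for all $z$ is large. Then there is a good $u$ with
$u(z)\in Z_z$ for all $z$. In particular there is a good system on every large
family.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) follows from (G1), in a game with two rounds.

(2) Goodness is a closed condition, since a test mentions only finitely many
states. Let $u,x$ be good and let $ux$ be on $A$. Choose $C_0(z)$ among the $w$
with $\{w':w+w'\in A(z)\}\in x(z+w)$, and then choose $C_1$ inside these
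finitely many sets. Apply Lemma~\ref{lem:combine} with two full steps.

(3) By Zorn's Lemma, extend the filters $\bigcap Z_z$ to a maximal assignment
of filters such that every family chosen from them is large. They contain the
set of words above $n$ by (G4), and they are ultrafilters by
Lemma~\ref{lem:big}(2).
\end{proof}

Fix a good $u$ and write $u_\gamma=u\rs\gamma$. For a set $\Gamma$ of cuts, call
a set $O$ of states \emph{$\Gamma$-open} if $1_O\le u_\gamma1_O$ for all
$\gamma\in\Gamma$. This defines a topology. The closure $\cl_\Gamma(B)$ is
obtained from $B$ by transfinitely often adding all $z$ such that, for some
$\gamma\in\Gamma$, the state $z+w$ has already been added for
$u_\gamma(z)$-most $w$. This assigns a rank to each element of the closure.

Assume that $z\in S_k$ and $u_\gamma1_B(z)=1$. By Lemma~\ref{lem:good}(1) we
can demand, when we choose $C_k$, that $\gamma\in\bd_k\cup\{\infty\}$ and that
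every step from $z$ in window $k$ with cut $\gamma$ leads into $B$. Any finite
number of such demands can be met together. We use this in two ways.
\begin{itemize}
\item If $\Gamma$ is finite and $O$ is $\Gamma$-open, we can \emph{protect} $O$
against $\Gamma$: in each window $k$, steps from $S_k\cap O$ with cuts in
$\Gamma$ stay in $O$.
\item If $z\in S_k\cap\cl_\Gamma(B)$, we can add a finite block of windows,
called a \emph{zone}, in which we can \emph{steer} from $z$ to $B$: by naming
suitable cuts in $\Gamma$ we reach $B$ within the zone, whichever steps we
receive. To see this, demand in each window, for each of its states in
$\cl_\Gamma(B)\setminus B$, that the steps with a suitable cut lower the rank.
By K\"onig's Lemma finitely many windows suffice. One zone can serve finitely
many pairs $(z,B)$.
\end{itemize}

\begin{Thm}\label{thm:absorb}
If $A$ is large and closed, there is a good system $y$ on $A$ such that
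$(y\rs\gamma)\,y=y$ for every cut $\gamma$.
\end{Thm}

\begin{proof}
By recursion on the cuts $\delta$ we choose $\delta$-systems $u_\delta$ and
$y_\delta$, starting with the identity for $\delta=0$, such that:
\begin{enumerate}
\item[(i)] Some good $u$ on $A$ satisfies $u\rs\gamma=u_\gamma$ and
$uy_\gamma=u$ for all $\gamma\le\delta$.
\item[(ii)] $y_\gamma y_\delta=y_\delta u_\delta=y_\delta$ for
$\gamma\le\delta$.
\item[(iii)] $y_\gamma1_O\le y_\delta1_O$ if $\gamma\le\delta$ and $O$ is
$[\gamma,\delta]$-open.
\end{enumerate}
At stage $\delta>0$, call $u$ \emph{suitable} if it is as in (i) for all
$\gamma<\delta$. By compactness and Lemma~\ref{lem:good}, the suitable systems
form a nonempty closed subsemigroup. Whenever a suitable $u$ is fixed, we write
$u_\beta=u\rs\beta$ also for $\beta\ge\delta$. For $\gamma<\delta$ and
$\beta\geq\gamma$ we get from (i) and (ii)
\begin{equation}\label{eq:abs}
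u_\beta y_\gamma=u_\beta u_\gamma=u_\beta,\qquad\text{and}\qquad
y_\beta y_\gamma=y_\gamma y_\beta=y_\beta\ \text{ if }\beta<\delta.
\end{equation}
Hence, if $O$ is $\Gamma$-open with $\Gamma\subseteq[\gamma,\infty]$, then
\begin{equation}\label{eq:prime}
O'=\{z\in O:y_\gamma1_O(z)=1\}\text{ is $\Gamma$-open},\quad
y_\gamma1_{O'}=y_\gamma1_O,\quad u1_{O'}=u1_O.
\end{equation}

\medskip
{\bf (a) Absorbing all smaller cuts.}
Let $\mathcal N$ be the compact set of all $\delta$-systems $x$ such that
$y_\gamma1_O\le x1_O$ whenever $\gamma<\delta$ and $O$ is
$[\gamma,\delta)$-open. It is a semigroup, as
$xx'1_O\ge x1_{O'}\ge y_\gamma1_{O'}=y_\gamma1_O$. We claim:
\begin{equation}\label{eq:eta}
\text{There is an idempotent $\eta\in\mathcal N$ with
$y_\gamma\eta=\eta y_\gamma=\eta$ for all $\gamma<\delta$.}
\end{equation}
In the proof we can ignore the rows $\ge\delta$, since fixing them turns an
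open set into an open set of states on $L\cap\delta$.

For an assignment $\cF=(\cF_z)$ of proper filters on the states, let
$(y_\beta\cF)_z$ consist of the sets that are in $\cF_{z+w}$ for
$y_\beta(z)$-most $w$. Call $\cF$ \emph{stable} if $\cF\subseteq y_\beta\cF$ for
all $\beta<\delta$. For example, let $\cF_z$ be generated by the
$[\gamma,\delta)$-open sets $O$ with $y_\gamma1_O(z)=1$, for $\gamma<\delta$. By
(iii) this is an increasing union of proper filters, and by~\eqref{eq:abs} it
is stable. It contains $\{z+w:w\text{ above }n\}$ for all $n$. Extend this
example to a maximal stable $\cF$.

By~\eqref{eq:abs}, the assignments $y_\beta\cF$ increase with $\beta$ and their
union is stable. So $y_\beta\cF=\cF$ for all $\beta<\delta$. Given a set $B$ of
states, let $P$ be the set of $z$ such that the complement of $B$ is not in
$\cF_z$. Then $y_\beta1_P=1_P$. So adding $B$ to $\cF_z$ for all $z\in P$
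preserves stability. By maximality, each $\cF_z$ is an ultrafilter. Thus $\cF$
defines an $x_0\in\mathcal N$ with $y_\beta x_0=x_0$ for all $\beta<\delta$.

Let $x_1$ be a cluster point of the net $(y_\beta)_{\beta<\delta}$. It lies in
the compact semigroup
$\{x\in\mathcal N:xy_\gamma=x\text{ for all }\gamma<\delta\}$. In this
semigroup, the $x$ with $y_\gamma x=x$ for all $\gamma<\delta$ form a right
ideal, which contains $x_0x_1$. This proves~\eqref{eq:eta}.

\medskip
{\bf (b) Multiplying a good system on the right.}
Let $u$ be suitable. Let $x$ be a $\delta$-system such that, for all
$\gamma<\delta$, we have $xy_\gamma=x$, and $y_\gamma1_O\le x1_O$ for all
$[\gamma,\delta]$-open $O$. We claim:
\begin{equation}\label{eq:rho}
\text{There is a $\rho$ such that $\rho x$ is suitable, and
$\rho\rs\delta=u_\delta$ if $u_\delta$ is idempotent.}
\end{equation}
Let $\mathcal R$ be the set of systems $\rho$ with $u1_O\le\rho1_O$ for all
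$[\delta,\infty]$-open $O$. We first check that every $\rho\in\mathcal R$ is as
required, except that $\rho x$ may not be good.

Since $A$ is closed, the set $\{z+w:w\in A(z)\}$ is $[0,\infty]$-open. So
$\rho x$ is on $A$. Clearly $\rho xy_\gamma=\rho x$. Next let $\gamma<\delta$,
and let $B$ be a set of states that depends only on the rows below $\gamma$.
Then $O=\{z\in B:u_\gamma1_B(z)=1\}$ is $[\gamma,\infty]$-open, and
$u1_O=u_\gamma1_B$. So
\[
u_\gamma1_B=u1_{O'}\le\rho1_{O'}\le\rho x1_O\le\rho x1_B,
\]
and therefore $(\rho x)\rs\gamma=u_\gamma$. If $u_\delta$ is idempotent, the
same definition of $O$ for $\gamma=\delta$ gives $u_\delta1_B\le\rho1_B$, so
$\rho\rs\delta=u_\delta$.

The conditions defining $\mathcal R$ concern each $\rho(z)$ separately, and
$(\rho x)(z)$ is a continuous function of $\rho(z)$. By
Lemma~\ref{lem:good}(3) it remains to show the following. Given a test
$(S,\bd,K,n)$ and sets $B_z$ ($z\in S$) with $\rho x1_{B_z}(z)=1$ for all
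$\rho\in\mathcal R$, we can answer in such a way that $z_i+w_i\in B_{z_i}$.

Let $\gamma=\max(\bd\cap\delta)$. Shrink $B_z$ to the set of states at which
$u_{\beta_1}\cdots u_{\beta_l}1_{B_z}=1$ for all increasing sequences from
$\bd\cap\delta$, including the empty one. This does not change $x1_{B_z}$, as
$xu_\beta=x$ for $\beta<\delta$. By~\eqref{eq:abs} it makes $B_z$ open for
$\bd\cap\delta$. By compactness there is a $[\delta,\infty]$-open $O_z$ such
that $u1_{O_z}(z)=1$ and $x1_{B_z}=1$ on $O_z$.

We build a window $J_0$ followed by zones $J_1,\dots,J_n$. Full steps from
$z\in S$ in $J_0$ shall lead into $O_z$. Throughout, we protect $O_z$ against
$(\bd\setminus\delta)\cup\{\infty\}$, and $B_z$ against $\bd\cap\delta$.

Assume that a zone starts with window $k$, and let $z'\in S_k$. Consider the
pairs $(z,\bar z)$ with $z\in S$, $\bar z\in S_k\cap O_z$ and
$\bar z\rs\delta=z'\rs\delta$. Let $B(z')$ be the set of states that, for each
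such pair, belong to $B_z$ once their rows $\ge\delta$ are replaced by those of
$\bar z$. Define $O(z')$ in the same way from the sets $O_z$. Then $O(z')$ is
$\{\delta\}$-open, it contains $z'$, and $x1_{B(z')}=1$ on it. Let $W$ be the
complement of $\cl_{[\gamma,\delta]}B(z')$. On $O(z')$ we have
$y_\gamma1_W\le x1_W=0$. So $u_\delta1_W(z')=u_\delta y_\gamma1_W(z')=0$, and
$z'\notin W$. We can therefore build the zone so that it allows us to steer
from each $z'\in S_k$ to $B(z')$ with cuts in $[\gamma,\delta]$.

Now apply Lemma~\ref{lem:combine}. If $\delta_i\ge\delta$, play full steps in
$J_0$ and in all zones not yet used for steering, and copy elsewhere. If
$\delta_i<\delta$, do the same, except in the last zone not yet used. There,
steer from the current state $z'$ to $B(z')$, and fill the rest of the zone with
cut $\gamma$. By induction, every answer consists of
\begin{itemize}
\item a full step, followed by steps with cuts in
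$(\bd\setminus\delta)\cup\{\infty\}$,
\item a steering path, which is either its own or an unchanged copy of an
earlier one,
\item steps with cuts in $\bd\cap\delta$.
\end{itemize}
The first part ends in $O_{z_i}$. The second part then ends in $B_{z_i}$, by
the definition of $B(z')$, and the third part stays there. This
proves~\eqref{eq:rho}.

\medskip
{\bf (c) Completing stage $\delta$.}
By~\eqref{eq:rho} for $x=\eta$, the compact semigroup of suitable $u$ with
$u\eta=u$ is nonempty. Choose an idempotent $u$ in it, and set
$u_\delta=u\rs\delta$ and $y_\delta=\eta u_\delta$. Then
$u_\delta\eta=u_\delta u_\delta=u_\delta$. This gives (ii), as well as
$u_\delta y_\delta=u_\delta$ and $y_\delta y_\gamma=y_\delta$. For (iii), note
that $y_\delta1_O\ge\eta1_O\ge y_\gamma1_O$. Now apply~\eqref{eq:rho} to this
$u$ and $x=y_\delta$. The resulting system $\rho y_\delta$ witnesses (i).

\medskip
{\bf (d) The system $y=y_\infty$.}
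Let $u=u_\infty$. By (iii) for $\gamma=0$, the ultrafilter $y(z)$ concentrates
on sums of $A$-paths that respect the function $h$ witnessing closedness. As
$y=yu$, the system $y$ is on $A$.

Fix a test $(S,\bd,K,n)$, and list $\bd\cup\{\infty\}$ as
$0=d_0<\dots<d_r=\infty$. For $z\in S$ and $1\le l\le r$, let $B^l_z$ satisfy
$y_{d_l}1_{B^l_z}(z)=1$. We show that we can answer in such a way that
\begin{equation}\label{eq:asc}
z_i+(w_i\rs d_l)\in B^l_{z_i}\quad\text{for all }i\text{ and }l.
\end{equation}
This implies that $y$ is good and that $y\rs\gamma=y_\gamma$ for all $\gamma$,
so the theorem follows from (ii).

By (iii), $y_{d_l}(z)$-most words lead from $z$ into
$\cl_{[d_l,d_{l+1}]}B_z^{l+1}$. Also, $y_{d_l}=y_{d_l}u_{d_l}$ is a
$d_l$-system and $u_{d_l}$ is an idempotent $d_l$-system. So, shrinking the
sets by downward induction on $l$, and setting $B_z^0=\{z\}$, we can assume:
\begin{itemize}
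\item $B^l_z\subseteq\cl_{[d_l,d_{l+1}]}B_z^{l+1}$ for $l<r$,
\item $B_z^l$ is obtained by adding to $z$ a set of words in the rows below
$d_l$ that depends only on $z\rs d_l$,
\item $B^l_z$ is $\{d_l\}$-open.
\end{itemize}
Build zones $J_{i,l}$ for $i<n$ and $1\le l\le r$, in lexicographic order.
Throughout, protect $B^l_z$ against $\{d_l\}$. The zone $J_{i,l}$ shall allow us
to steer from each of its initial states in $B_z^{l-1}$ to $B_z^l$, with cuts in
$[d_{l-1},d_l]$.

Assume $\delta_i=d_j$. We copy until $J_{i,j+1}$ begins. In $J_{i,l}$, for
$l=j+1,\dots,r$, we steer to $B^l_{z_i}$ and fill the rest of the zone with cut
$d_l$. After that we play full steps, so the zones of later rounds remain
available. By induction on $i$, each answer has the following property for
every $l$: its path reaches $B^l_{z_i}$ using cuts $\le d_l$, and uses only
cuts $\ge d_l$ afterwards. Indeed, for $l\le j$ this is inherited from the
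parent. In particular the copied part ends in $B^j_{z_i}$, so the steering can
begin. Restricting the path to $d_l$ gives~\eqref{eq:asc}.
\end{proof}

\subsection{The forcing, preservation of cardinals}

Let $\Sigma_1=2^{\omega_1}$ and $\Sigma_2=2^{\omega_2}$, always computed in the
ground model. For distinct $\sigma,\tau\in\Sigma_i$ let $\Delta(\sigma,\tau)$
be the first place where they differ. Only part~(1) of the next definition is
needed to add the long tower. Part~(2) builds the short tower, and part~(3)
prepares the second forcing.

\begin{Def}
A condition $q\in Q$ consists of a number $m$ and the following objects.
\begin{enumerate}
\item A parameter $(L,e,s,\Pi)$ with $L\subseteq\omega_2$ and $e(0)=m$, and a
large closed family $A$.
\item An ordinal $\zeta<\omega_1$, a finite-to-one
$e_1:\zeta\to\omega\setminus m$, and sets $a_\xi\subseteq\omega$ for
$\xi<\zeta$. If $\xi<\xi'$, $t\ge e_1(\xi),e_1(\xi')$ and $t\in a_{\xi'}$, then
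$t\in a_\xi$. The set
$N=\{t:t\in a_\xi\text{ whenever }e_1(\xi)\le t\}$ is infinite.
\item A countable $X\subseteq\Sigma_1\cup\Sigma_2$, a finite-to-one
$e_2:X\to\omega\setminus m$, and values $g(\sigma,t)\in2^t$ for $\sigma\in X$
and $t<e_2(\sigma)$. The function $\Delta$ maps pairs from $X\cap\Sigma_1$ into
$\zeta$, and pairs from $X\cap\Sigma_2$ into $L$.
\end{enumerate}
We set $q'\le q$ if
\begin{itemize}
\item $m,L,\Pi,\zeta,X$ do not decrease, and the old $a_\xi$ are unchanged,
\item on the old indices $e'=\max(e,m')$, and likewise for $e_1$ and $e_2$,
\item $e'(\gamma)\ge e'(\gamma^L)$ for all $\gamma\in L'$ with
$\gamma^L\ne\infty$,
\item $g'$ agrees with $g$ at all but finitely many points of the domain of $g$,
\item $s'\rs L=s$, or $s'\rs L=s+w$ for some $w\in A(s)$,
\item $w\in A'(z)$ implies $w\rs L\in A(z\rs L)$.
\end{itemize}
The extension is \emph{pure} if $m'=m$, $s'\rs L=s$ and $g'\supseteq g$.
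\end{Def}

The order is transitive, because the families are closed. There are conditions
with $L=\{0\}$ and $\Pi=\emptyset$: take all nonempty words. We write $m^q$,
$L^q$, etc.\ when necessary.

For $n\ge m$, let $q^{[n]}\le q$ result from replacing $m$ by $n$, raising all
values of $e,e_1,e_2$ to at least $n$, extending $g$ by zeros, and keeping only
the words above $n$. A \emph{variant} of $q$ is obtained by changing $s$ at
finitely many inactive pairs and $g$ at finitely many places. This does not
change the set of states, so a variant is a condition. If only $g$ is changed,
it is equivalent to $q$.

By Lemma~\ref{lem:rows}, we can add any countable set of rows by a pure
extension, giving them sufficiently large $e$-values. We can enlarge $\zeta$ by
letting all new $a_\xi$ be one fixed infinite subset of $N$. Hence we can also
add any countable set to $X$.

So a generic filter $G$ gives sets $a_\xi$ for $\xi<\omega_1$ and
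$b_\beta=\bigcup_{q\in G}s^q[\beta]$ for $\beta<\omega_2$. They are infinite,
since $A(s)$ contains arbitrarily late words with nonempty core. If $q\in G$,
the rows $\beta<\gamma$ of $q$ are active at $t$, and $t\in b_\gamma$, then
$t\in b_\beta$. In particular both sequences are $\subseteq^*$-decreasing.

\begin{Lem}\label{lem:cc}
Under CH, $Q$ is $\aleph_2$-cc.
\end{Lem}

\begin{proof}
By the $\Delta$-system lemma, among any $\aleph_2$ conditions there are two, $q$
and $q'$, with the same $m$, the same $\Pi$ and the same part~(2), whose
parts~(3) agree on $X\cap X'$, and whose parts~(1) are either equal or related
as in Lemma~\ref{lem:double}. In the second case pass to $q^{[n]}$ and
$q'^{[n]}$ with $n\ge e(\min M)$. Then $e(\gamma)\ge e(\min M')$ for all
$\gamma\in M$. Take the union of the two conditions, with the intersection of
the pullbacks as family. Finally add the missing values of $\Delta$ to $L$ and
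$\zeta$, as above. The result extends $q$ and $q'$.
\end{proof}

\begin{Lem}\label{lem:seal}
For $n\in\omega$ let $D_n\subseteq Q$ be closed under pure extensions. For every
$q$ there are a pure extension $q^*$ and numbers $m_0<m_1<\cdots$ with the
following property. Let $E_k$ be the finite set of those elements of
$L^{q^*}\cup X^{q^*}$ whose value under $e^{q^*}$ or $e_2^{q^*}$ is less than
$m_k$. Call a variant of $q^{*[m_k]}$ a \emph{$k$-variant} if all changes are
inside $E_k\times m_k$. Then for $n\le k$, every $k$-variant that has a pure
extension in $D_n$ is itself in $D_n$.
\end{Lem}

Note that for each $r\le q^*$ and all large $k$, the condition $r^{[m_k]}$ is a
pure extension of a $k$-variant.

\begin{proof}
We construct conditions $q_k$ with $m^{q_k}=m_k$, starting with $q_0=q$. In
$q^*$, each index will get the $e$-value (or $e_1$-, $e_2$-value), the trunk and
the $g$-values that it had when it first appeared. So $E_k$ is known at
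stage~$k$.

Starting with $q_k$, go through all pairs consisting of an $n\le k$ and a change
inside $E_k\times m_k$. If the current condition, changed in this way, has a
pure extension in $D_n$, pass to that extension and undo the change. Call the
result $r_k$. Let $L_k$ be its set of rows and $A_k$ its family, and let $h_k$
witness closedness. We can assume that all words of $A_k$ are above
$h_k(\delta)$ for all rows $\delta\in E_k$.

Choose a creature inside $A_k$ that passes the following test: the states are
those differing from the trunk inside $E_k\times m_k$, the cuts are $0$ and the
rows in $E_k$, the submeasures come from $k$ times the sum of the first $k$
promises in some bookkeeping, and there are $k$ rounds. Choose $m_{k+1}$ larger
than all times of this creature and than some element of
$N^{r_k}\setminus m_k$. Set $q_{k+1}=r_k^{[m_{k+1}]}$.

In $q^*$, a nonempty word $w$ following $z$, with first time in
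$[m_k,m_{k+1})$, belongs to $A(z)$ iff $w\rs L_k\in A_k(z\rs L_k)$. Indices that
appear after stage $k$ are inactive before $m_{k+1}$. So the chosen creatures
show that $A$ is large, and $N^{q^*}$ is infinite. $A$ is closed: let
$h(\delta)$ bound the numbers $h_k(\delta^{L_k})$, where defined, for the
finitely many $k$ with $\delta\notin E_k$. So $q^*$ is a condition. As
$q^{*[m_k]}$ is a pure extension of $r_k$, it is as required.
\end{proof}

\begin{Cor}\label{cor:card}
Every countable set of ordinals in $V[G]$ is covered by a countable set in $V$.
Under CH, $Q$ preserves all cardinals.
\end{Cor}

\begin{proof}
Let $D_n$ consist of the conditions deciding the $n$-th ordinal. Every value
that is possible below $q^*$ is forced by one of the countably many
$k$-variants. Now use Lemma~\ref{lem:cc}.
\end{proof}

\subsection{Rapid reading}

Assume that $q\in G$ has the family $\langle\bar C\rangle$, with $m_0=m^q$. Let
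\[
z_k=s\cup\{(\beta,t):\beta\in L,\ e(\beta)\le t<m_k,\ t\in b_\beta\}.
\]
Then $z_0=s$, $z_k\in S_k$, and $z_{k+1}$ results from $z_k$ by a step in
window $k$.

\begin{Lem}\label{lem:read}
Let $\dot p$ be a name for an element of $\prod_jF_j$, where $(F_j)\in V$ is a
sequence of finite sets, and let $\dot f$ be a name for an element of
$\omega^\omega$. Every condition has a pure extension of the form just
described, together with a function $v$ on its states, such that the extension
forces the following for all $k$.
\begin{enumerate}
\item $\dot p(j)=v(z_k)(j)$ for all $j\le m_k$.
\item If at some time in window $k$ all active rows of $L$ fire, then
$\dot f(m_k)<m_{k+1}$.
\end{enumerate}
In particular, a name for an element of a finite set can be decided by a pure
extension.
\end{Lem}

\begin{proof}
Let $q^*$ be given by Lemma~\ref{lem:seal} for the sets $D_j$ of conditions
deciding $\dot p(j)$ and $\dot f(j)$. Say that a state $z$ of $q^*$
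\emph{decides $j$} if for some $n$, and hence for all large $n$, the variant of
$q^{*[n]}$ with trunk $z$ is in $D_j$. In that case let $\chi(z)(j)$ be the
value of $\dot p(j)$; otherwise let it be a new symbol $*$. If $r\le q^*$ is in
$D_j$, then $s^r\rs L$ decides $j$, with the same values.

Take $y$ from Theorem~\ref{thm:absorb} for the family $A$ of $q^*$, and let
$v=y\chi$. Then $(y\rs\gamma)v=v$ for all cuts $\gamma$. If $z$ decides $j$,
then $v(z)(j)=\chi(z)(j)$, as $y$ is on $A$. Since $y$ is good, we can choose
$\langle\bar C\rangle\subseteq A$ such that for $z\in S_k$ and $j\le m_k$
\begin{itemize}
\item every step $w$ from $z$ in window $k$ satisfies $v(z+w)(j)=v(z)(j)$,
\item every full one also satisfies $\chi(z+w)(j)=v(z)(j)$.
\end{itemize}
For those of these finitely many states $z+w$ that decide $m_k$, we let
$m_{k+1}$ exceed both a witness $n$ and the value of $\dot f(m_k)$. Replace $A$
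by $\langle\bar C\rangle$, and let $G$ contain the resulting condition.

For (1), take an extension $r\in G\cap D_j$ with $m^r\ge m_k$. The state
$z=s^r\rs L$ is reached from $z_k$ by steps in windows $\ge k$. So
$p(j)=v(z)(j)=v(z_k)(j)$.

In (2) the step in window $k$ must be full. So
$\chi(z_{k+1})(m_k)=p(m_k)\ne*$, and the variant of $q^{*[m_{k+1}]}$ with trunk
$z_{k+1}$ forces $\dot f(m_k)<m_{k+1}$. This variant is in $G$: it is weaker
than any extension in $G$ whose trunk includes a later full step.
\end{proof}

\section{No P-points and no rapid ultrafilters}

From now on we assume the hypothesis of the Main Theorem, and $G$ is
$Q$-generic. Functions called $f$ are strictly increasing, with $f(j)>j$. Two
numbers $j,t$ are \emph{$f$-close} if $j<f(t)$ and $t<f(j)$.

\subsection{The two towers}

In this subsection we work in $V[G]$. To apply Lemma~\ref{lem:read} to a
function $p:\omega\to[0,1]$, we first round $p(j)$ up to a multiple of $2^{-j}$.
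This increases any sum of values by at most $2$.

\begin{Lem}\label{lem:avoid}
For every interval partition $(I_i)\in V$ there is an increasing sequence
$(n_l)\in V$ with the following property: If $p:\omega\to[0,1]$ satisfies
$\sum_{i<n_l}p(i)\le l$ for all $l$, then $\varphi_p(b_\beta)<\infty$ for some
$\beta$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:promise} and density, some condition in $G$ has a promise
$K^*$ for this partition. Let $(n_l)$ be the corresponding sequence. Given any
stronger condition and a name for the rounded function $p$, pass to an
extension $q$ as in Lemma~\ref{lem:read}. For a state $z$ whose last active
pair has time $t$, let $p_z$ be $v(z)\rs(t+1)$, extended by zeros. Let
$\psi(z)=\varphi_{p_z}$ if this is defined and in $K^*$, and $\psi(z)=0$
otherwise. For $z=z_k$, the submeasures $\psi(z)$ and $\varphi_p$ agree on the
subsets of $t+1$.

Add a row $\gamma$ above $L^q$. By Lemma~\ref{lem:rows} we can choose a new
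window sequence $\bar C'$ inside the pullback, whose windows are unions of old
windows, such that
\[
\psi((z+w)\rs L^q)(w[\gamma])<2^{-l}\quad\text{for all }w\in C'_l(z).
\]
Row $\gamma$ fires only in full steps. So the condition with family
$\langle\bar C'\rangle$ forces that the part of $b_\gamma$ in the $l$-th new
window has $\varphi_p$-mass less than $2^{-l}$.
\end{proof}

\begin{Lem}\label{lem:bounded}
For every $f$ there are $\beta<\omega_2$ and an interval partition in $V$ such
that, for almost all $t\in b_\beta$, every $j$ that is $f$-close to $t$ lies in
the same interval as $t$.
\end{Lem}

\begin{proof}
Take $q\in G$ as in Lemma~\ref{lem:read}(2), and $\gamma$ above $L^q$. For
large $k$, if $b_\gamma$ meets window $k$, then $f(m_k)<m_{k+1}$. Apply
Lemma~\ref{lem:avoid} to the partition into windows (extending the first one
down to $0$), and let $J_l$ be the union of the windows $k$ with
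$n_l\le k<n_{l+1}$. Give weight $1/2$ to the first and to the last window in
$J_l$ that meet $b_\gamma$, and weight $0$ to all others. We get
$\beta\ge\gamma$ such that $b_\beta$ meets only finitely many weighted windows.

So for almost all $t\in b_\beta$, the interval $J_l$ containing $t$ has windows
that meet $b_\gamma$ both before and after the window of $t$. Hence
$f(\min J_l)\le t$ and $f(t)\le\max J_l$.
\end{proof}

\begin{Cor}\label{cor:sep}
For every $f$ there are $\beta<\omega_2$ and $\xi<\omega_1$ such that only
finitely many pairs in $b_\beta\times a_\xi$ are $f$-close.
\end{Cor}

\begin{proof}
It is enough to find, for each interval partition in $V$, a $\xi$ such that
only finitely many intervals meet both $a_\xi$ and $b_0$. Given a condition,
choose $\langle\bar C\rangle\subseteq A$ so sparse that infinitely many
intervals meet $N$ but contain no time of any $C_k$. Let the new set $a_\zeta$
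be the part of $N$ in these intervals.
\end{proof}

For $\beta<\omega_2$ let $\mathcal H_\beta$ be the set of functions obtained by
applying a Borel map coded in $V$ to $(b_\gamma)_{\gamma\in R}$, for some
countable $R\subseteq\beta$ in $V$. By CH in $V$, we have
$|\mathcal H_\beta|\le\aleph_1$.

\begin{Lem}\label{lem:selector}
Let $\delta<\omega_2$ have cofinality $\omega_1$. Assume that
$p:\omega\to[0,1]$ satisfies $\sum_{j<t'}p(j)\le t$ whenever $t<t'$ are
consecutive elements of $b_\delta$. Then there are $\beta<\delta$ and
$f\in\mathcal H_\beta$ such that
\[
\sum\{p(j):j\text{ is not $f$-close to any element of }b_\delta\}<\infty.
\]
\end{Lem}

\begin{proof}
Round $p$, and take $q\in G$ and $v$ as in Lemma~\ref{lem:read}, with
$\delta\in L$. For a finite set $z$ of active pairs in rows $\ge\delta$, and
for $j$ in window $k$, let
\[
p_z(j)=v\bigl(s\cup(z_{k+1}\rs\delta)\cup z\bigr)(j),
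\]
reading $*$ as $0$. Choose $f$ such that $f(j)\ge m_{k+1}$ for $j$ in window
$k$, and such that for each $t\geq m_0$ and each of the finitely many $z$ with
times $\le t$,
\begin{equation}\label{eq:alt}
\sum_{j\ge f(t)}p_z(j)<2^{-t}\qquad\text{or}\qquad\sum_{t<j<f(t)}p_z(j)>t+2.
\end{equation}
The least such $f$ is a Borel function of
$(b_\gamma)_{\gamma\in L\cap\delta}$. So it is in $\mathcal H_\beta$ for some
$\beta<\delta$.

Let $t<t'$ be consecutive in $b_\delta$, with $t\ge e(\delta)$, and let $t'$ lie
in window $k$. No active row $\ge\delta$ of $L$ fires strictly between $t$ and
$t'$. So $p=p_z$ on the interval $(t,m_k)$, where $z$ records the active firings
of these rows up to time $t$. If $f(t)\le m_k$, the second alternative
in~\eqref{eq:alt} is impossible. So in any case $p$ has mass less than $2^{-t}$
on $[f(t),m_k)$. All other elements of $[t,t')$ are $f$-close to $t$ or to $t'$.
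\end{proof}

\subsection{The random part}

We still work in $V[G]$. Let $\Omega$ be the compact group
$\prod_{\sigma\in\Sigma_1\cup\Sigma_2}\prod_{t\in\omega}2^t$. Each Baire subset
of $\Omega$ depends on countably many $\sigma$. So by Corollary~\ref{cor:card} it
is \emph{supported} by $X^q$ for some $q\in G$.

Fix $q\in G$ and a time $t$. Call $\sigma\in X$ active if $t\ge e_2(\sigma)$.
Two distinct active $\sigma,\tau\in\Sigma_2$ are \emph{linked} if
$t\notin b_\beta$ for some active row $\beta\le\Delta(\sigma,\tau)$ of $q$. For
$\Sigma_1$ we use the same definition with the sets $a_\xi$ and the function
$e_1$. This gives an equivalence relation on the active elements of $X$, since
being linked means agreeing below the least active row that does not fire. For
all large $t$,
\begin{equation}\label{eq:link}
\sigma,\tau\text{ are linked at }t\iff
t\notin b_{\Delta(\sigma,\tau)}\quad
(\text{or }t\notin a_{\Delta(\sigma,\tau)},\text{ respectively}).
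\end{equation}

Define a probability measure $\mu_q$ on the coordinates in $X\times\omega$ as
follows. If $\sigma$ is inactive at $t$, the coordinate $(\sigma,t)$ has the
value $g(\sigma,t)$. Each class of linked active elements at time $t$ gets a
common value, uniformly distributed in $2^t$. All these values are independent.

Let $q'\le q$ be in $G$ and $t\ge m^{q'}$. Then $q$ and $q'$ define the same
links on $X^q$ at $t$. For $\Sigma_1$ this is clear. For $\Sigma_2$, assume that
a new active row $\gamma\le\Delta(\sigma,\tau)$ does not fire. Then
$\gamma^L\le\Delta(\sigma,\tau)$ is active by the definition of the order, so it
does not fire either. Hence the projection of $\mu_{q'}$ to $X^q$ and the
measure $\mu_q$ have the same marginal outside finitely many coordinates. They
are equal if the extension is pure.

\begin{Def}
A Baire set supported by $X^q$, where $q\in G$, is \emph{null} if all its
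translates by finitely supported elements of $\Omega$ have $\mu_q$-measure zero.
Let $\BB$ be the algebra of Baire sets modulo null sets.
\end{Def}

By the above, this does not depend on $q$, and the null sets form a proper
$\sigma$-ideal. Let $\nu_q$ be a convex combination, with positive
coefficients, of the countably many finite translates of $\mu_q$. The sets
supported by $X^q$ form a $\sigma$-subalgebra $\BB_q$ of $\BB$, namely the
measure algebra of $\nu_q$. Each countable subset of $\BB$ lies in some $\BB_q$.

\begin{Lem}\label{lem:ccc}
$\BB$ is ccc.
\end{Lem}

\begin{proof}
First note that for every non-null $E$ there are arbitrarily strong $r\in G$
with $\mu_r(E)>1/2$. Indeed, $E$ is positive for a finite translate of some
$\mu_q$. By martingale convergence, for all large $n$ it has conditional measure
$>1/2$ given suitable values of the active coordinates before time $n$. Take
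$r\le q$ in $G$ with $n=m^r$ large, and change $g^r$ accordingly.

In $V$, let $\dot{\mathcal E}$ be a name for a set of non-null Baire sets with
pairwise null intersections. Let $D$ be the set of $r$ forcing that some
$E\in\dot{\mathcal E}$ is supported by $X^r$ and has $\mu_r(E)>1/2$. This set is
closed under pure extensions. Below any given condition, take $q^*$ and $(m_k)$
as in Lemma~\ref{lem:seal} for $D$. We show that $q^*$ forces all elements of
$\dot{\mathcal E}$ to be supported by $X^{q^*}$. This suffices, as $\BB_{q^*}$
is ccc.

Otherwise there are $r\le r_0\le q^*$ and $\dot E$ such that $r$ forces that
$\dot E\in\dot{\mathcal E}$ is supported by $X^{r_0}$ but not by $X^{q^*}$, and
that $\mu_{r_0}(\dot E)>1/2$. Let $k$ be large. Consider the variants of
$r^{[m_k]}$ that restore the values of $g^{r_0}$ and take arbitrary values at the
pairs $(\sigma,t)$ with $\sigma\in X^{r_0}$ and $e_2^{r_0}(\sigma)\le t<m_k$.
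There are finitely many of them, they are all equivalent to $r^{[m_k]}$, and
each is a pure extension of a $k$-variant. They force that $\mu_{r_0}$ is a
convex combination of the projections of their measures.

By the last statement of Lemma~\ref{lem:read}, one of them has a pure extension
$r'$ forcing $\mu_{r'}(\dot E)>1/2$. So $r'\in D$, and the corresponding
$k$-variant is in $D$ as well. Thus $r'$ forces that some element of
$\dot{\mathcal E}$ is supported by $X^{q^*}$ and has $\mu_{r'}$-measure $>1/2$.
This element must be $\dot E$, a contradiction.
\end{proof}

So $\BB$ is complete, and every $\BB$-name for a real is a name for one of the
measure algebras $\BB_q$. In particular $\BB$ is $\omega^\omega$-bounding.

\subsection{Proof of the main theorem}

Let $H$ be $\BB$-generic over $V[G]$, and let $(c_{\sigma,t})$ be the generic
point of $\Omega$. It avoids all null sets coded in $V[G]$. By
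Corollary~\ref{cor:card} and Lemma~\ref{lem:ccc}, all cardinals are preserved.

\begin{Lem}\label{lem:norapid}
There is no rapid ultrafilter in $V[G][H]$.
\end{Lem}

\begin{proof}
Assume that $U$ is rapid, and let $\delta<\omega_2$ have cofinality $\omega_1$.
There is $Y\in U$ with $|Y\cap t'|\le t$ for all consecutive $t<t'$ in
$b_\delta$. In $V[G]$, choose a $\BB_q$-name $\dot Y$ for $Y$ that is forced to
satisfy these inequalities, and let $p(j)$ be the $\nu_q$-probability of
$j\in\dot Y$. By Lemma~\ref{lem:selector} and the Borel--Cantelli Lemma, there
are $\beta(\delta)<\delta$ and $f_\delta\in\mathcal H_{\beta(\delta)}$ such that
almost all elements of $Y$ are $f_\delta$-close to an element of $b_\delta$.

By Fodor's Lemma and $|\mathcal H_\beta|\le\aleph_1$, a single $f$ is $f_\delta$
for unboundedly many $\delta$. Let $(I_i)\in V$ be the partition that
Lemma~\ref{lem:bounded} gives for $f$. Since the tower is decreasing, we get
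\begin{equation}\label{eq:near}
\bigcup\{I_i:I_i\cap b_\beta\ne\emptyset\}\in U
\quad\text{for all }\beta<\omega_2.
\end{equation}
Take $(n_l)$ from Lemma~\ref{lem:avoid}. There is $Y\in U$ with
$|Y\cap\min I_{n_l}|\le l$ for all $l$. Again choose a name that is forced to
satisfy this, and let $p(i)$ be the probability that it meets $I_i$. Then
$\varphi_p(b_\beta)<\infty$ for some $\beta$. So only finitely many $I_i$ meet
both $Y$ and $b_\beta$, contradicting~\eqref{eq:near}.
\end{proof}

\begin{Lem}\label{lem:nop}
There is no P-point in $V[G][H]$.
\end{Lem}

\begin{proof}
Assume that $U$ is a P-point. For infinite $b\subseteq\omega$ and $j\geq\min b$,
let $\last_b(j)$ be the largest element of $b$ that is $\le j$. Call a tower
\emph{far} if for every $f\in V[G]$ it has a member $b$ such that
\begin{equation}\label{eq:far}
\{j:f(\last_b(j))\le j\}\in U.
\end{equation}
In that case~\eqref{eq:far} holds for all later members as well. One of our two
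towers is far. Otherwise a single $f$ would witness both failures, so for all
$\beta$ and $\xi$ the numbers $\last_{b_\beta}(j)$ and $\last_{a_\xi}(j)$ would
be $f$-close for $U$-most $j$. This contradicts Corollary~\ref{cor:sep}. Let
$\omega_i$ be the length of a far tower.

We regard $2^t$ as a subgroup of $2^\omega$. For $\sigma\in\Sigma_i$ set
\[
T_\sigma(j)=\sum_{t\le j}c_{\sigma,t}\in2^\omega,\qquad
\ell_\sigma=\lim_{j\to U}T_\sigma(j).
\]
As $U$ is a P-point, $T_\sigma$ converges to $\ell_\sigma$ along some
$Y_\sigma\in U$. The real $\ell_\sigma$ has a name in some $\BB_q$. Approximating
this name in measure, we get in $V[G]$ a sequence of functions
$F_{\sigma,n}:\Omega\to2^n$, each depending on finitely many coordinates, such
that $\ell_\sigma\rs n=F_{\sigma,n}(c)$ for almost all $n$. As $\BB$ is
$\omega^\omega$-bounding, there is $f_\sigma\in V[G]$ such that for all $n$
\begin{itemize}
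\item $T_\sigma(j)\rs n=\ell_\sigma\rs n$ whenever $j\in Y_\sigma$ and
$j\ge f_\sigma(n)$,
\item $F_{\sigma,n}$ depends only on coordinates with times below $f_\sigma(n)$.
\end{itemize}
Let $\alpha(\sigma)<\omega_i$ be the index of a member of the tower that
satisfies~\eqref{eq:far} for $f_\sigma$. By the cardinal arithmetic in $V$,
there are only $\aleph_i$ possible pairs
$(\alpha(\sigma),\sigma\rs\alpha(\sigma))$, while $|\Sigma_i|>\aleph_i$. So
there are $\sigma\ne\tau$ with
$\Delta(\sigma,\tau)\ge\alpha(\sigma)=\alpha(\tau)$. Let $b$ be the member of
the tower with index $\Delta(\sigma,\tau)$, and let $f=\max(f_\sigma,f_\tau)$.
Then~\eqref{eq:far} holds for $b$ and $f$.

Set $T=T_\sigma+T_\tau$. By~\eqref{eq:link} we have $c_{\sigma,t}=c_{\tau,t}$
for almost all $t\notin b$. So $T(j)=T(\last_b(j))$ for large $j$. Let
$t_0<t_1<\cdots$ enumerate those $t\in b$ whose successor in $b$ is larger than
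$f(t)$. This sequence is in $V[G]$, it is infinite by~\eqref{eq:far}, and
$t_{n+1}>f(t_n)\ge f(n)$. If $j\in Y_\sigma\cap Y_\tau$ is large and
$f(\last_b(j))\le j$, then $\last_b(j)=t_{n+1}$ for some $n$, and $j\ge f(n)$.
Therefore
\begin{equation}\label{eq:hit}
T(t_{n+1})\rs n=F_{\sigma,n}(c)+F_{\tau,n}(c)
\end{equation}
holds for infinitely many $n$.

Now work in $V[G]$, with a $q\in G$ that supports all these events. For large
$n$, the indices $\sigma$ and $\tau$ are active and not linked at $t=t_{n+1}$.
So under $\mu_q$, and under each of its finite translates,
$c_{\sigma,t}+c_{\tau,t}$ is uniformly distributed in $2^t$ and independent of
all coordinates with earlier times. Everything else in~\eqref{eq:hit} depends
only on such coordinates. So~\eqref{eq:hit} has probability $2^{-n}$, and the
set of points that satisfy it infinitely often is null. This is a contradiction.
\end{proof}

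It remains to compute the cardinals. The reals
$(c_{\sigma,t})_{t\in\omega}$ for $\sigma\in\Sigma_2$ are pairwise different
by~\eqref{eq:link}, so $2^{\aleph_0}\ge\mu$. Since $|Q|=\mu=\mu^{\aleph_1}$, the
chain conditions give $2^{\aleph_0}=\mu$. By Corollary~\ref{cor:sep}, the
$\aleph_2$ many functions
\[
j\mapsto\max\bigl(\min(b_\beta\setminus j),\ \min(a_\xi\setminus j)\bigr)
\]
form a dominating family in $V[G]$, and hence in $V[G][H]$. Finally
$\mathfrak d>\aleph_1$, since there is no Q-point. Together with
Lemmas~\ref{lem:norapid} and~\ref{lem:nop}, this shows that $Q*\dot\BB$ is as
required in the Main Theorem.\qed

\end{document}
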